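\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{definition}[problem]{Definition}
\newtheorem{openquestion}[problem]{Open Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Np}{\mathbb{N}_{+}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Primes}{\mathsf{Primes}}
\newcommand{\Free}{\mathsf{Free}}
\newcommand{\Only}{\mathsf{Only}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Pick}{\mathsf{Pick}}
\newcommand{\Link}{\mathsf{Link}}
\newcommand{\Same}{\mathsf{Same}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\PHalt}{\mathrm{P}^{\mathrm{HALT}}}

\title{Universality of integer expressions is undecidable}
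\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An integer expression describes a set of numbers, or equivalently a language over one letter.
It is built from constants by union, intersection, complement, and elementwise addition and multiplication, and it has no variables.
We prove that the universality and membership problems for integer expressions are undecidable.
This answers a question raised by McKenzie and Wagner in 2003.
For circuits, in which subexpressions may be shared, we determine the exact complexity over the natural numbers: both problems are complete for polynomial time with an oracle for the halting problem.
They stay undecidable for circuits with a single addition gate, which adds~$1$, whereas without addition they are known to be in PSPACE.
We also show that the sets described by fixed expressions capture the polynomial hierarchy, up to polynomial-time reductions.
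All the lower bounds come from a translation of second-order logic into integer expressions, in which a finite structure is stored in the prime factors of one number.
\end{abstract}

\section{Introduction}

A universality problem asks whether a given description covers every word.
Over a one-letter alphabet a word is just its length, and concatenation is addition.
The star-free expressions over this alphabet are thus the integer expressions of Stockmeyer and Meyer \cite{SM73}, built from numbers by Boolean operations and addition, and their universality can be decided in polynomial space.
In this paper we settle what happens when lengths can also be multiplied.

Let $\D$ be one of $\Np=\{1,2,\ldots\}$, $\N=\{0,1,\ldots\}$ and $\Z$. For $X,Y\subseteq\D$ put
\[
X+Y=\{x+y : x\in X,\ y\in Y\},\qquad X\times Y=\{xy : x\in X,\ y\in Y\},\qquad \overline{X}=\D\setminus X .
\]
A \emph{circuit over $\D$} is a finite acyclic circuit whose inputs are singletons $\{c\}$, with $c\in\D$ written in binary, and whose gates are $\cup$, $\cap$, $\overline{\phantom{x}}$, $+$ and $\times$.
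It is an \emph{expression} if it is a tree.
We use the same letter for a circuit and for the set computed at its output.

\begin{problem}[Universality]\label{pbm:univ}
Given an expression or a circuit $C$ over $\D$, is $C=\D$?
\end{problem}

\begin{problem}[Membership]\label{pbm:mem}
Given an expression or a circuit $C$ over $\D$ and a number $\ell\in\D$ in binary, is $\ell\in C$?
\end{problem}

The \emph{emptiness} problem asks whether $C=\emptyset$, and the \emph{equivalence} problem asks whether two circuits compute the same set.

\subsection{Motivation}

\subsubsection*{Lengths as witnesses.}
Our starting point is the work of Gawrychowski, Lange, Rampersad, Shallit and Szyku{\l}a \cite{GLRSS}, who regard a language as a succinct description of a set of lengths.
They prove that it is NEXPTIME-complete to decide whether an NFA accepts all words of some length.
In their reduction, the prime divisors of a single integer store a computation table, and a formula about divisibility searches the table for an error.
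The formula has variables, but their range is bounded, and this bounds the size of the table.

Integer expressions make the opposite trade.
They range over all the divisors of a number, without any bound, but they have no variables.
When a test for $n\in X\times Y$ splits $n$ into two factors, the factors are examined separately and are never compared.
We show that a single integer can nevertheless store an arbitrary finite structure in a form that an expression can read.

\subsubsection*{Circuits over sets of numbers.}
McKenzie and Wagner \cite{MW07} studied Problem~\ref{pbm:mem} over $\N$ for the various sets of allowed gates, continuing \cite{SM73,Yang01}.
For circuits, it is NEXPTIME-complete without complement, and PSPACE-complete without addition or without multiplication.
With all five operations they left its decidability open.
They observed that an algorithm would tell us whether Goldbach's conjecture holds, because the primes are definable.

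The same question arises over $\Z$ \cite{Travers06}, and for equivalence \cite{GHRTW10} and emptiness \cite{BBDGMT20}.
Over $\Np$, membership is PSPACE-complete \cite{Breunig07}, but universality still expresses Goldbach's conjecture.
Pratt-Hartmann and D\"untsch \cite{PD09} studied which sets and functions circuits can define.
Undecidability was known for several problems that involve \emph{unknowns}: satisfiability of circuits with unassigned inputs \cite{GRTW10}, balance problems \cite{Dose19}, and equations over sets of numbers \cite{JO14}.
To the best of our knowledge, the original question, which has no unknowns, has remained open.

\subsection{Contribution}

In Section~\ref{sec:pos} we work over $\Np$.
We translate every second-order sentence into an expression whose elements encode the finite models of the sentence.
It follows that universality is undecidable, and that the least number missed by an expression has no computable bound.
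The only number theory needed here is the Chinese remainder theorem and Dirichlet's theorem on primes in arithmetic progressions.

In Section~\ref{sec:zero} we answer the question of McKenzie and Wagner: membership over $\N$ is undecidable, already for expressions.
For circuits it is complete for $\PHalt$, the class of languages decidable in polynomial time with an oracle for the halting problem.
We obtain undecidability over $\Z$ as well.

In Section~\ref{sec:fixed} we fix the expression.
A language belongs to the polynomial hierarchy if and only if it reduces to the set described by some expression.

In Section~\ref{sec:one} we find how much addition is needed for undecidability.
One gate of the form $X+\{1\}$ is enough, and by \cite{MW07} this is optimal.
This part uses a sieve.

Table~\ref{tab:summary} lists the results.
All reductions in the paper are polynomial-time many-one reductions.

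\begin{table}[htb]\centering\small\renewcommand{\arraystretch}{1.25}
\caption{Circuits with all five operations. Each undecidable problem is undecidable for expressions too.}\label{tab:summary}
\medskip
\begin{tabular}{|l|c|c|c|}\hline
 & over $\Np$ & over $\N$ & over $\Z$\\\hline
Universality, emptiness, equivalence & co-RE-complete & $\PHalt$-complete & undecidable\\\hline
Membership & PSPACE-complete \cite{Breunig07} & $\PHalt$-complete & undecidable\\\hline
\end{tabular}
\end{table}

Besides the encoding by prime divisors, two of our ingredients have precedents.
A connective that splits a structure in two is known to simulate quantifiers in spatial logics; see Kuncak and Rinard \cite{KR04}.
Valuations at two different primes are known to make the first-order theory of addition undecidable, by a theorem of Villemaire \cite{Villemaire92}.
Both results concern logics with variables, and our proofs use neither.

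We first record some easy reductions.

\begin{lemma}\label{lem:easy}
The following hold both for circuits and for expressions.
\begin{enumerate}
\item Over each $\D$, universality, emptiness and equivalence reduce to one another. If $0\in\D$, then they are also interreducible with membership.
\item A circuit over $\Np$ can be converted in polynomial time into a circuit over $\N$ that computes the same set.
\end{enumerate}
The conversion, and the reductions between universality, emptiness and membership, introduce no addition gates.
\end{lemma}
\begin{proof}
(1) The set $C$ is universal if and only if $\overline C$ is empty.
Two sets are equal if and only if their symmetric difference is empty, and $\emptyset=\{1\}\cap\{2\}$.
We have $\ell\in C$ if and only if $\{\ell\}\cap\overline{C}$ is empty.
If $0\in\D$, then $C$ is empty if and only if $0\in\overline{\{0\}\times C}$.

(2) Replace each complement $\overline{Y}$ by $\overline{Y\cup\{0\}}$.
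\end{proof}

\section{The case of positive integers}\label{sec:pos}

In this section $\D=\Np$.
The following sets are defined without addition:
\[
G=\overline{\{1\}},\qquad \Np=\{1\}\cup G,\qquad \Primes=G\cap\overline{G\times G}.
\]
For a set $P$ of primes, let
\[
\Free(P)=\overline{P\times\Np},\qquad \Only(P)=\Free(\Primes\cap\overline{P}).
\]
These consist of the numbers having no prime factor in $P$, and all prime factors in $P$, respectively.
Both contain~$1$.

The plan is to divide the primes into sorts, with one sort for each variable of a sentence.
The prime factors of $n$ of a given sort are the possible values of the variable.
To assign a value, we divide out all of them except one.
The chosen prime then stays inside the number, where later tests can find it by its sort.
A relation between two chosen primes is tested by looking at their product.

\subsection{Frames}

We isolate the properties of the sorts and tests that the construction needs.

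\begin{definition}
Let $h,a\ge1$. A \emph{frame of type $(h,a)$} consists of pairwise disjoint sets of primes $P_0,\ldots,P_h$ and arbitrary sets $S_1,\ldots,S_a\subseteq\Np$.

The frame is \emph{rich} if for every $m\ge1$ there are distinct primes $q_0,\ldots,q_{m-1}\in P_0$ with the following property.
For every $i\in\{1,\ldots,h\}$ and all $u_1,\ldots,u_a\in\{0,\ldots,m-1\}$, there is a prime $p=p(i;u_1,\ldots,u_a)\in P_i$ such that
\begin{equation}\label{eq:rich}
pq_u\in S_s\iff u=u_s\qquad\text{for all $1\le s\le a$ and $0\le u<m$.}
\end{equation}
\end{definition}

An \emph{expression over a frame} is built from $\{1\}$, $P_0,\ldots,P_h$, $S_1,\ldots,S_a$ by Boolean operations and~$\times$.
Addition will be used only to define the frame itself.

Fix a frame, not necessarily rich. We call $0,\ldots,h$ the \emph{sorts}.
For $n\in\Np$, let $n_i$ be the largest divisor of $n$ that lies in $\Only(P_i)$.
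For a divisor $d$ of $n_i$, let
\[
n[i\gets d]=d\cdot n/n_i .
\]
This replaces $n_i$ by $d$ and leaves $n_j$ unchanged for $j\ne i$.
The \emph{$s$-th value} of a prime $p$ is the set
\[
\val_s(p)=\{q : q\text{ is a prime factor of }n_0\text{ and }pq\in S_s\}.
\]
It depends on $n$ only through $n_0$, which will always be clear from the context.

\subsection{Gadgets}

In the following gadgets, $Y$ is an arbitrary expression over the frame.

\medskip
\noindent\textbf{$\bullet$ Subset Gadget.}\\
This gadget discards some of the prime factors of sort $i$:
\[
\Sub_i(Y)=\Only(P_i)\times Y.
\]

\noindent\textbf{$\bullet$ Picking Gadget.}\\
This gadget discards all the prime factors of sort $i$ except one:
\[
\Pick_i(Y)=\Sub_i\bigl(Y\cap(P_i\times\Free(P_i))\bigr).
\]

\begin{lemma}\label{lem:pick}
For every $n\in\Np$ and every sort $i$:
\begin{enumerate}
\item $n\in\Sub_i(Y)$ if and only if $n[i\gets d]\in Y$ for some divisor $d$ of $n_i$;
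\item $n\in\Pick_i(Y)$ if and only if $n[i\gets p]\in Y$ for some prime factor $p$ of $n_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The divisors $c$ of $n$ in $\Only(P_i)$ are exactly the divisors of $n_i$, and $n/c=n[i\gets n_i/c]$. This gives (1).
For (2), note that $n[i\gets d]\in P_i\times\Free(P_i)$ if and only if $d$ is prime.
\end{proof}

\noindent\textbf{$\bullet$ Comparison Gadget.}\\
This gadget compares the values of two primes that have been picked.
For sorts $i,j\ge1$ and $s,t\in\{1,\ldots,a\}$, let
\begin{align*}
\Link_{i,s}&=\bigl((P_i\times P_0)\cap S_s\bigr)\times\Np,\\
\Same(i,s;j,t)&=\overline{\Pick_0(\Link_{i,s}\mathbin{\triangle}\Link_{j,t})},
\end{align*}
where $\triangle$ is the symmetric difference.

\begin{lemma}\label{lem:same}
If $n_i$ and $n_j$ are primes, then $n\in\Same(i,s;j,t)$ if and only if $\val_s(n_i)=\val_t(n_j)$.
\end{lemma}
\begin{proof}
Let $q$ be a prime factor of $n_0$.
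The only divisor of $n[0\gets q]$ in $P_i\times P_0$ is $n_iq$.
So $n[0\gets q]\in\Link_{i,s}$ if and only if $q\in\val_s(n_i)$, and likewise for $j$ and $t$.
By Lemma~\ref{lem:pick}, the number $n$ lies in $\Same(i,s;j,t)$ if and only if no $q$ belongs to exactly one of the two values.
\end{proof}

\subsection{From sentences to expressions}

We consider second-order sentences $\Phi$ with equality over a finite relational signature $\sigma$.
All arities are positive, and all structures are finite and nonempty.
We may assume that $\Phi$ is built from atoms and truth constants by $\neg$, $\wedge$ and $\exists$, and that no variable is quantified twice.

Let $a\ge 1$ be the largest arity of a symbol of $\sigma$ or a relation variable of $\Phi$, with $a=1$ if there is none.
Let $x_1,\ldots,x_k$ be the first-order variables; by adding unused ones we ensure that $k\ge a$.
The variable $x_i$ gets sort $i$.
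The symbols of $\sigma$ and the relation variables get distinct sorts $k+1,\ldots,h$, and we identify each of them with its sort.
We call $(h,a)$ the \emph{type} of $\Phi$.

\begin{theorem}\label{thm:translation}
Given $\Phi$ of type $(h,a)$, one can compute in polynomial time an expression $E_\Phi$ over a frame of type $(h,a)$ with the following properties.
For each such frame, there is a set of \emph{valid} numbers $n$, each with an associated $\sigma$-structure $\mathfrak A(n)$, such that:
\begin{enumerate}
\item $E_\Phi=\{n : n\text{ is valid and }\mathfrak A(n)\models\Phi\}$;
\item if the frame is rich, then every $\sigma$-structure is isomorphic to $\mathfrak A(n)$ for some valid $n$.
\end{enumerate}
In particular, over a rich frame, $E_\Phi\neq\emptyset$ if and only if $\Phi$ has a finite model.
\end{theorem}
\begin{proof}
\emph{The structure stored in a number.}
For $n\in\Np$, a first-order variable $x_i$, and a relation symbol or relation variable $R$ of arity $c$, put
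\begin{align*}
U_i(n)&=\{\val_1(p) : p\text{ is a prime factor of }n_i\},\\
R(n)&=\{(\val_1(p),\ldots,\val_c(p)) : p\text{ is a prime factor of }n_R\}.
\end{align*}
We call $n$ valid if the following conditions hold.
\begin{itemize}
\item[(V1)] The sets $U_1(n),\ldots,U_k(n)$ are all equal to one nonempty set $U$.
\item[(V2)] For every relation variable $R$, say of arity $c$, the set $R(n)$ contains the set $U^c$ of all $c$-tuples over $U$.
\end{itemize}
In this case $\mathfrak A(n)$ has universe $U$, and it interprets a symbol $R\in\sigma$ of arity $c$ as $R(n)\cap U^c$.

\medskip
\emph{The translation.}
We define an expression $[\psi]$ for each formula $\psi$:
\begin{gather*}
[\mathrm{true}]=\Np,\qquad [\mathrm{false}]=\overline{\Np},\qquad [x_i=x_j]=\Same(i,1;j,1),\\
[R(x_{i_1},\ldots,x_{i_c})]=\Pick_R\Bigl(\,\bigcap_{s=1}^{c}\Same(R,s;i_s,1)\Bigr),\\
[\neg\psi]=\overline{[\psi]},\qquad [\psi\wedge\chi]=[\psi]\cap[\chi],\\
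[\exists x_i\,\psi]=\Pick_i([\psi]),\qquad [\exists R\,\psi]=\Sub_R([\psi]).
\end{gather*}
As usual, $\forall$ abbreviates $\neg\exists\neg$. Let
\[
V=\Pick_1(\Np)\ \cap\bigcap_{\substack{1\le i,j\le k\\ i\ne j}}[\forall x_i\exists x_j\ x_i=x_j]\ \cap\ \bigcap_{R}\,[\forall x_1\ldots\forall x_c\ R(x_1,\ldots,x_c)],
\]
where $R$ ranges over the relation variables and $c$ is the arity of $R$.
We set $E_\Phi=V\cap[\Phi]$.
The gadgets $\Sub$ and $\Pick$ use their argument only once, so $E_\Phi$ has polynomial size as a tree and is computable in polynomial time.

\medskip
\emph{The set $V$ consists of the valid numbers.}
Let $n$ be arbitrary, and apply Lemmas~\ref{lem:pick} and~\ref{lem:same}.
The first term of $V$ contains $n$ if and only if $U_1(n)\ne\emptyset$.
The term for $(i,j)$ contains $n$ if and only if $U_i(n)\subseteq U_j(n)$.
The term for $R$ contains $n$ if and only if $R(n)$ contains every tuple whose $s$-th entry lies in $U_s(n)$ for $s=1,\ldots,c$.
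Together these are (V1) and (V2).

\medskip
\emph{Proof of (1).}
Fix a valid $n$, and let $\psi$ be an occurrence of a subformula in $\Phi$.
Call a variable \emph{active} if $\psi$ lies in the scope of its quantifier.
Call a divisor $n'$ of $n$ \emph{suitable} for $\psi$ if
\begin{itemize}
\item $n'_i$ is prime for every active first-order variable $x_i$, and
\item $n'_i=n_i$ for every sort $i$ that does not belong to an active variable.
\end{itemize}
In particular $n'_0=n_0$, so values are the same for $n'$ as for $n$.
A suitable $n'$ determines an assignment to the active variables in $\mathfrak A(n)$, namely $x_i\mapsto\val_1(n'_i)$ and $R\mapsto R(n')\cap U^c$.
We show by induction on $\psi$ that a suitable $n'$ lies in $[\psi]$ if and only if $\psi$ holds in $\mathfrak A(n)$ under this assignment.

Truth constants and Boolean connectives are immediate, and the case $x_i=x_j$ is Lemma~\ref{lem:same}.
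By Lemmas~\ref{lem:pick} and~\ref{lem:same}, we have $n'\in[R(x_{i_1},\ldots,x_{i_c})]$ if and only if
\[
(\val_1(n'_{i_1}),\ldots,\val_1(n'_{i_c}))\in R(n').
\]
This tuple lies in $U^c$, and $R(n')=R(n)$ when $R\in\sigma$. So the condition says that the atom is true.

Let $\psi=\exists x_i\,\chi$.
The variable $x_i$ is not active at $\psi$, so $n'_i=n_i$.
For each prime factor $p$ of $n_i$, the number $n'[i\gets p]$ is suitable for $\chi$, and it extends the assignment by $x_i\mapsto\val_1(p)$.
By (V1), these values range over exactly $U$.
The claim follows from Lemma~\ref{lem:pick}(2).

Let $\psi=\exists R\,\chi$. Again $n'_R=n_R$.
For each divisor $d$ of $n_R$, the number $n'[R\gets d]$ is suitable for $\chi$, and it extends the assignment by giving $R$ a subset of $U^c$.
Every subset arises: by (V2), each of its tuples comes from a prime factor of $n_R$, and we take for $d$ the product of one such prime per tuple.
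The claim follows from Lemma~\ref{lem:pick}(1).

Taking $\psi=\Phi$ and $n'=n$ proves (1).

\medskip
\emph{Proof of (2).}
Let $\mathfrak B$ be a $\sigma$-structure on $\{0,\ldots,m-1\}$, and take the primes provided by richness.
We pad tuples with zeros to length $a$.
Let $n$ be the product of
\begin{itemize}
\item the primes $q_0,\ldots,q_{m-1}$;
\item the primes $p(i;u)$, for $1\le i\le k$ and $0\le u<m$;
\item the primes $p(R;u_1,\ldots,u_c)$, for each $R\in\sigma$ and each tuple in $R^{\mathfrak B}$;
\item the primes $p(R;u_1,\ldots,u_c)$, for each relation variable $R$ and each tuple of its arity.
\end{itemize}
By \eqref{eq:rich}, we have $\val_s(p(i;u_1,\ldots,u_a))=\{q_{u_s}\}$.
Hence $n$ is valid, and $u\mapsto\{q_u\}$ is an isomorphism from $\mathfrak B$ to $\mathfrak A(n)$.
\end{proof}

\subsection{A rich frame}

We write $v_\lambda(x)$ for the exponent of a prime $\lambda$ in a nonzero integer $x$.

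\begin{lemma}\label{lem:frame}
Given $h$ and $a$ in unary, one can compute in polynomial time expressions over $\Np$ that describe a rich frame of type $(h,a)$.
\end{lemma}
\begin{proof}
Let $\lambda_1<\cdots<\lambda_a$ be the first $a$ odd primes, and let $M$ be the least prime greater than both $\lambda_a$ and $2h+2$. Put
\[
P_i=\{p\text{ prime} : p\equiv i+1 \pmod M\},\qquad
S_s=\{d\ge2 : v_{\lambda_s}(d-1)\text{ is odd}\}.
\]
The sets $P_0,\ldots,P_h$ are disjoint.
For $1\le c\le D$, the expression $\Res(c,D)=\{c\}\cup\bigl(\{c\}+(\{D\}\times\Np)\bigr)$ describes the positive integers congruent to $c$ modulo $D$.
A power $\lambda^j$ is congruent to $\lambda$ modulo $\lambda^2-1$ exactly when $j$ is odd. Therefore
\begin{align*}
P_i&=\Primes\cap\Res(i+1,M),\\
S_s&=\Bigl(\bigl(\Only(\{\lambda_s\})\cap\Res(\lambda_s,\lambda_s^2-1)\bigr)\times\Free(\{\lambda_s\})\Bigr)+\{1\}.
\end{align*}

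To prove richness, fix $m$, and let $b\ge1$ be least with $2^b\ge m$.
For $u<m$ with binary digits $\varepsilon_1,\ldots,\varepsilon_b$, put
\[
c_s(u)=1+\sum_{j=1}^{b}\varepsilon_j\lambda_s^{2j}.
\]
If $u\ne u'$, then $v_{\lambda_s}(c_s(u)-c_s(u'))=2j$, where $j\le b$ is the first index at which their digits differ.

Choose primes $q_u$ and $p=p(i;u_1,\ldots,u_a)$ such that, for all $s=1,\ldots,a$,
\begin{equation}\label{eq:congruences}
\begin{aligned}
q_u&\equiv 1 \pmod M, &\qquad q_u&\equiv c_s(u) \pmod{\lambda_s^{2b+2}},\\
p&\equiv i+1 \pmod M, &\qquad p\cdot\bigl(c_s(u_s)+\lambda_s^{2b+1}\bigr)&\equiv 1 \pmod{\lambda_s^{2b+2}}.
\end{aligned}
\end{equation}
By the Chinese remainder theorem, each line specifies one residue class modulo $M\prod_s\lambda_s^{2b+2}$, and this class is coprime to the modulus.
So the primes exist by Dirichlet's theorem.
The $q_u$ lie in different classes and hence are distinct.
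Finally,
\[
pq_u-1\equiv p\cdot\bigl(c_s(u)-c_s(u_s)-\lambda_s^{2b+1}\bigr)\pmod{\lambda_s^{2b+2}},
\]
and $\lambda_s\nmid p$.
Thus $v_{\lambda_s}(pq_u-1)$ equals $2b+1$ if $u=u_s$, and is even otherwise.
This is \eqref{eq:rich}.
\end{proof}

\subsection{Reduction from the halting problem}

We use Trakhtenbrot's theorem \cite{Trakhtenbrot50}; see \cite[Chapter~9]{Libkin04}.
We recall its standard proof, because in Section~\ref{sec:zero} we need to know how the sentence depends on the input of the machine.

\begin{proposition}\label{pro:trakhtenbrot}
Given a deterministic one-tape Turing machine $\mathcal M$ and $t\ge0$ in unary, one can compute in polynomial time a first-order sentence $\Phi(\beta_1,\ldots,\beta_t)$, with binary relation symbols and placeholders $\beta_1,\ldots,\beta_t$ for truth constants, such that the following holds.
For all $b_1,\ldots,b_t\in\{0,1\}$, the sentence $\Phi(b_1,\ldots,b_t)$ has a finite model if and only if $\mathcal M$ halts on $b_1\cdots b_t$.
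\end{proposition}
\begin{proof}
We may assume that the head never moves left of its initial cell and that a halting configuration repeats forever.
There is a symbol $<$, and there is a binary relation for each possible content of a cell, that is, for each tape symbol with or without a state.
The sentence says that $<$ is a linear order with more than $t$ elements, and that each pair (row, column) has exactly one content.
It also says that the first row is the initial configuration, that the head is never in the last column, that each cell of a later row follows from the neighbouring cells in the preceding row by the rules of $\mathcal M$, and that the last row contains a halting state.
The input is described by clauses saying that the $i$-th input cell holds $1$ if $\beta_i$ is true, and $0$ otherwise.
The finite models are the square tables that contain a halting computation.
\end{proof}

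\begin{theorem}\label{thm:positive}
Over $\Np$, universality, emptiness and equivalence are co-RE-complete, both for expressions and for circuits.
\end{theorem}
\begin{proof}
Membership over $\Np$ is decidable by recursion on the circuit, since a positive integer has finitely many decompositions as a sum or a product of two positive integers.
So emptiness is in co-RE.

Given $\mathcal M$, take $\Phi$ from Proposition~\ref{pro:trakhtenbrot} with $t=0$, and substitute the expressions of Lemma~\ref{lem:frame} into $E_\Phi$.
By Theorem~\ref{thm:translation}, the resulting expression is empty if and only if $\mathcal M$ does not halt on the empty input.
Lemma~\ref{lem:easy} transfers the result to the other two problems.
\end{proof}

\begin{corollary}
The least number missing from a non-universal expression over $\Np$ is not bounded by any computable function of the size of the expression.
\end{corollary}
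\begin{proof}
With such a bound, finitely many membership tests would decide universality.
\end{proof}

\section{The case where zero is allowed}\label{sec:zero}

Over $\N$, the gate $\{0\}\times Y$ tests whether $Y$ is empty, and the rest of the circuit can use the answer.
We show that such gates are exactly as powerful as queries to the halting problem.
Here HALT is the set of Turing machines that halt on the empty input.

\begin{theorem}\label{thm:natural}
Over $\N$, membership, universality, emptiness and equivalence are undecidable for expressions, and they are $\PHalt$-complete for circuits.
\end{theorem}
\begin{proof}
The first claim follows from Theorem~\ref{thm:positive} and Lemma~\ref{lem:easy}.
For the second claim, by Lemma~\ref{lem:easy} it suffices to place emptiness in $\PHalt$ and to prove that membership is hard.

\emph{Upper bound.}
We process the gates in topological order and determine which of them are empty.
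Suppose that this is known for all the gates before a gate $Y$.
With this information, membership in $Y$ can be decided by recursion on the circuit.
Indeed, the only test that is not a finite search is $0\in Y_1\times Y_2$, and it holds if and only if one of $Y_1,Y_2$ contains $0$ and the other is nonempty.
So we can write down, in polynomial time, a machine that searches for an element of $Y$.
One oracle query tells us whether it halts.

\emph{Lower bound.}
Consider a polynomial-time machine with oracle HALT, and an input $w$.
We may assume that it makes exactly $t$ queries, where $t$ is polynomial in $|w|$, whatever the answers are.
For $j\le t$, let $\mathcal M_j$ be the following machine.
On input $b_1\cdots b_{j-1}$, it simulates the oracle machine on $w$ with these answers until the $j$-th query, and then runs the queried machine.
Let $\mathcal M_{t+1}$ halt on $b_1\cdots b_t$ if and only if these answers lead to acceptance.
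All these machines can be constructed in polynomial time.
Let $\Phi_j(\beta_1,\ldots,\beta_{j-1})$ be the sentence of Proposition~\ref{pro:trakhtenbrot} for $\mathcal M_j$.

We build gates $Z_1,\ldots,Z_{t+1}$ in order, each computing either $\Np$ or $\emptyset$.
Translate $\Phi_j$ by Theorem~\ref{thm:translation} and Lemmas~\ref{lem:frame} and~\ref{lem:easy}(2), using the gate $Z_i$ as the translation of $\beta_i$.
Call the result $E_j$, and put
\[
Z_j=(\{0\}\times E_j)+\overline{\{0\}}.
\]
Thus $Z_j=\Np$ if $E_j$ is nonempty, and $Z_j=\emptyset$ otherwise.
These two sets are the translations of true and false.
By induction on $j\le t$, we have $Z_j=\Np$ if and only if the correct answer to the $j$-th query is positive.
Hence $w$ is accepted if and only if $1\in Z_{t+1}$.
The gates $Z_i$ are shared, so the circuit has polynomial size.
\end{proof}

Over $\Z$ we use the same construction on sets that are closed under negation.

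\begin{theorem}
Over $\Z$, membership, universality, emptiness and equivalence are undecidable for expressions.
\end{theorem}
\begin{proof}
For $Y\subseteq\Np$, let $\pm Y=\{1,-1\}\times Y$.
This map commutes with $\cup$, $\cap$ and $\times$, and $\pm(\Np\setminus Y)=\Z\setminus(\pm Y\cup\{0\})$.
So $\pm\Primes$, $\pm\Only(\{\lambda\})$ and $\pm\Free(\{\lambda\})$ have expressions over $\Z$.
The same holds for $\pm E_\Phi$ once the sets of the frame, closed under negation, have such expressions.
By Theorem~\ref{thm:translation}, Proposition~\ref{pro:trakhtenbrot} and Lemma~\ref{lem:easy}, it suffices to exhibit a rich frame of this kind.

Take $M$ and $\lambda_s$ from Lemma~\ref{lem:frame}.
Let $P'_i$ consist of the primes congruent to $i+1$ or $-(i+1)$ modulo $M$.
These sets are disjoint because $M>2h+2$, and
\[
\pm P'_i=\pm\Primes\cap\bigl((\{M\}\times\Z)+\{i+1,-i-1\}\bigr).
\]
For $\lambda=\lambda_s\ge3$, the numbers $1,-1,\lambda,-\lambda$ are distinct modulo $\lambda^2-1$. Hence
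\[
W_s=\Bigl(\bigl(\pm\Only(\{\lambda\})\cap((\{\lambda^2-1\}\times\Z)+\{\lambda\})\bigr)\times\pm\Free(\{\lambda\})\Bigr)+\{1\}
\]
is the set of integers $d\ne1$ with $v_\lambda(d-1)$ odd. It does not contain $0$.
Let $S'_s=\{|d| : d\in W_s\}$, so that $\pm S'_s=\{1,-1\}\times W_s$.

The primes chosen in \eqref{eq:congruences} satisfy $pq_u\equiv1\pmod{\lambda_s}$, so $-pq_u\notin W_s$.
Thus $pq_u\in S'_s$ if and only if $pq_u\in S_s$, and the same primes show that the new frame is rich.
\end{proof}

\section{The case where the expression is fixed}\label{sec:fixed}

We now ask how complex a single definable set can be, with its elements written in binary.
The upper bound below is known \cite{PD09}, and we show that it is tight.

\begin{theorem}
A language belongs to the polynomial hierarchy if and only if it reduces to the set described by some expression over $\N$.
\end{theorem}
\begin{proof}
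Membership of $n$ in a sum, or of $n\ge1$ in a product, is expressed by existential quantification over numbers at most $n$.
Membership of $0$ in a fixed set is a constant.
By induction, every expression describes a set in the polynomial hierarchy, and the hierarchy is closed under reductions.

Conversely, let $L$ belong to the hierarchy.
By the theorem of Fagin and Stockmeyer \cite{Fagin74,Stockmeyer76}, there is a second-order sentence $\Phi$ such that $w\in L$ if and only if $\mathfrak B_w\models\Phi$.
Here $\mathfrak B_w$ is the usual ordered structure of the word $w$ with an end marker, so it has $m=|w|+1$ elements.
Take $E_\Phi$ over the frame of Lemma~\ref{lem:frame}, converted by Lemma~\ref{lem:easy}(2).
Map $w$ to the number $n$ built from $\mathfrak B_w$ in the proof of Theorem~\ref{thm:translation}(2).
Then $w\in L$ if and only if $n\in E_\Phi$.

It remains to compute $n$ in polynomial time.
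The numbers $h$, $a$, $M$ and $\lambda_s$ are constants, and $b\le\log_2m+1$.
So the modulus $D=M\prod_s\lambda_s^{2b+2}$ of \eqref{eq:congruences} is bounded by a polynomial in $m$.
By Linnik's theorem \cite[Chapter~18]{IK04}, every residue class coprime to $D$ contains a prime of magnitude $D^{O(1)}$.
Each required prime can therefore be found by exhaustive search in time polynomial in $m$, and $n$ is a product of at most $m+hm^a$ such primes.
\end{proof}

\section{The case of a single addition}\label{sec:one}

Theorem~\ref{thm:translation} uses addition only through the frame.
We now obtain a rich frame from one addition gate.
Let $\Omega(x)$ be the number of prime factors of $x$, counted with multiplicity.
The condition $\Omega(x)\le r$ needs no addition, since it describes the complement of the product of $r+1$ copies of $G$.
We use it in place of the parity of a valuation.

\subsection{Almost-prime values}

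The next lemma is a routine application of the sieve.
We include the proof because it is essential that $r$ does not depend on the coefficients or on the progression.
We use two standard results.

\medskip
\noindent\textbf{$\bullet$ The fundamental lemma of the sieve} \cite[Chapter~6]{FI10}.\\
We need the following weak form. For every $K>1$ there is a $\tau\ge1$ with this property.
Let $\mathcal A$ be a finite sequence of positive integers, let $H>0$ and $z\ge2$, and let $\mathcal P$ be a set of primes less than $z$.
Let $g$ be a multiplicative function with $0\le g(\lambda)<1$ for $\lambda\in\mathcal P$ and
\begin{equation}\label{eq:dimension}
\prod_{\lambda\in\mathcal P,\ w\le\lambda<w'}(1-g(\lambda))^{-1}\le K\Bigl(\frac{\log w'}{\log w}\Bigr)^2\qquad\text{for all }2\le w<w'.
\end{equation}
For each product $d$ of distinct primes from $\mathcal P$, write the number of terms of $\mathcal A$ divisible by $d$ as $g(d)H+e_d$.
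Then the number of terms with no prime factor in $\mathcal P$ is at least
\begin{equation}\label{eq:sieve}
\frac H2\prod_{\lambda\in\mathcal P}(1-g(\lambda))-\sum_{d\le z^\tau}|e_d|,
\end{equation}
where $d$ ranges over those products.

\medskip
\noindent\textbf{$\bullet$ The Bombieri--Vinogradov theorem} \cite[Chapter~17]{IK04}.\\
Let $\pi(x;d,c)$ count the primes $p\le x$ with $p\equiv c\pmod d$, let $\varphi$ be Euler's function, and let
\[
\Delta(x,d)=\max_{\gcd(c,d)=1}\bigl|\pi(x;d,c)-\li(x)/\varphi(d)\bigr|.
\]
Then $\sum_{d\le x^{2/5}}\Delta(x,d)=O(x/\log^Bx)$ for every fixed $B$.

\begin{lemma}\label{lem:sieve}
There is an absolute constant $r\in\Np$ with the following property.
Let $a_1,a_2$ be positive multiples of $6$, and let $c,D\ge1$ be such that $c(a_1c-1)(a_2c-1)$ is coprime to $D$.
Then there are infinitely many primes $p\equiv c\pmod D$ with $\Omega(a_1p-1)\le r$ and $\Omega(a_2p-1)\le r$.
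\end{lemma}
\begin{proof}
Let $F(y)=(a_1y-1)(a_2y-1)$.
For squarefree $d$, let $\rho(d)$ be the number of roots of $F$ modulo $d$, and put $g(d)=\rho(d)/\varphi(d)$.
Every root is coprime to $d$, and $\rho(d)\le2^{\Omega(d)}$.
For a prime $\lambda\ge5$ we have $g(\lambda)\le2/(\lambda-1)\le1/2$.
By Mertens' theorem, \eqref{eq:dimension} holds with an absolute constant $K$ for every set $\mathcal P$ of primes that are at least $5$.
Let $\tau$ be the corresponding absolute constant.

For large $x$, let $\mathcal A$ consist of the numbers $F(p)$ for the primes $p\le x$ with $p\equiv c\pmod D$.
Put $z=x^{1/(3\tau)}$ and $H=\li(x)/\varphi(D)$, and let $\mathcal P$ consist of the primes less than $z$ that do not divide $6D$.
For a product $d$ of distinct primes from $\mathcal P$, the conditions $p\equiv c\pmod D$ and $d\mid F(p)$ select $\rho(d)$ residue classes modulo $Dd$, all coprime to $Dd$.
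Hence $|e_d|\le2^{\Omega(d)}\Delta(x,Dd)$.

For $d\le x^{1/3}$ we have the trivial bound $\Delta(x,Dd)=O(x/d)$.
Also, the sum of $4^{\Omega(d)}/d$ over squarefree $d\le x$ is at most $\prod_{\lambda\le x}(1+4/\lambda)=O(\log^4x)$.
The Cauchy--Schwarz inequality and the Bombieri--Vinogradov theorem with $B=12$ give
\[
\sum_{d\le x^{1/3}}|e_d|\le
\Bigl(\sum_{d\le x^{1/3}}4^{\Omega(d)}\Delta(x,Dd)\Bigr)^{1/2}
\Bigl(\sum_{d\le x^{1/3}}\Delta(x,Dd)\Bigr)^{1/2}
=O\Bigl(\frac{x}{\log^4x}\Bigr),
\]
where all three sums are over products of distinct primes from $\mathcal P$.
By \eqref{eq:dimension} with $w=2$ and $w'=z$, the first term of \eqref{eq:sieve} is at least $x/\log^3x$ times a positive constant depending on $D$.
So \eqref{eq:sieve} tends to infinity with $x$.

Suppose that a term $F(p)$ of $\mathcal A$ has no prime factor in $\mathcal P$.
It is coprime to $6D$ by the hypotheses, so all its prime factors are at least $z$.
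For large $x$ we have $a_sp-1\le x^2=z^{6\tau}$, and so $\Omega(a_sp-1)\le6\tau$ for $s=1,2$.
Take $r=\lceil6\tau\rceil$.
\end{proof}

\subsection{A rich frame from one gate}

Fix $h$, let $M$ be the least prime greater than $h+1$, and let $r$ be as in Lemma~\ref{lem:sieve}. The set
\[
X=(\{2M\}\times\Np)\ \cup\ \bigl(\Free(\{2\})\cap\{x:\Omega(x)\le r\}\bigr)
\]
has an expression over $\Np$ without addition.
Our only addition gate is
\[
T=X+\{1\}.
\]
For $c\ge1$, write $T/c=\{d\in\Np : cd\in T\}$.
For $0\le i\le h$, choose an odd positive $g_i<2M$ with $g_i(i+1)\equiv1\pmod M$. Put
\begin{equation}\label{eq:frame}
P_i=\Primes\cap\overline{\{2\}}\cap(T/g_i),\qquad S_s=T/(6sM)\quad(s=1,2).
\end{equation}

\begin{lemma}\label{lem:oneframe}
The sets \eqref{eq:frame} form a rich frame of type $(h,2)$.
\end{lemma}
\begin{proof}
For an odd prime $p$, the number $g_ip-1$ is even and positive, so it lies in $X$ if and only if it is divisible by $M$.
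Thus $P_i$ consists of the odd primes congruent to $i+1$ modulo $M$, and these sets are disjoint.
The number $6sMd-1$ is odd, so $d\in S_s$ if and only if $\Omega(6sMd-1)\le r$.

Given $m$, take any distinct primes $q_0,\ldots,q_{m-1}\in P_0$.
They are odd, so the $2m$ numbers $6sMq_u$ are distinct.
Fix $i\ge1$ and $u_1,u_2<m$.
Put $a_s=6sMq_{u_s}$ for $s=1,2$, and let $\mathcal B$ be the set of the other $2m-2$ numbers.
For each $b\in\mathcal B$ choose a different prime $\lambda_b$, larger than all the $2m$ numbers.
Let $D=M\prod_{b\in\mathcal B}\lambda_b^{r+1}$, and choose $c\ge1$ with
\[
c\equiv i+1\pmod M,\qquad bc\equiv1\pmod{\lambda_b^{r+1}}\quad\text{for all }b\in\mathcal B.
\]
Then $c$ is coprime to $D$.
So is $a_sc-1$, because it is congruent to $-1$ modulo $M$, and to $(a_s-b)c\not\equiv0$ modulo $\lambda_b$.

Lemma~\ref{lem:sieve} gives an odd prime $p\equiv c\pmod D$ with $\Omega(a_sp-1)\le r$ for $s=1,2$.
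This prime lies in $P_i$.
For each $b\in\mathcal B$ we have $\lambda_b^{r+1}\mid bp-1$, so $\Omega(bp-1)>r$.
This is \eqref{eq:rich}.
\end{proof}

A circuit has no gate that divides $T$ by a constant.
We avoid the division by computing every set only up to a known scaling factor.

\begin{theorem}
Consider circuits with exactly one addition gate, which has the form $X+\{1\}$.
For these circuits, universality over $\Np$ is co-RE-complete, and universality and membership over $\N$ are undecidable.
\end{theorem}
\begin{proof}
Given a machine $\mathcal M$, take $\Phi$ from Proposition~\ref{pro:trakhtenbrot} with $t=0$.
It has type $(h,2)$ for some $h$.
Substituting \eqref{eq:frame} into $E_\Phi$ gives a tree of Boolean operations and products whose leaves are singletons and sets $T/c$.
By Theorem~\ref{thm:translation} and Lemma~\ref{lem:oneframe}, its value is empty if and only if $\mathcal M$ does not halt.

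Write $cY$ for $\{c\}\times Y$.
For each node of the tree, with value $Y$, we construct a constant $c\ge1$ and a gate computing $cY$.
For a singleton, take $c=1$.
For a leaf $T/c$, use
\[
c(T/c)=T\cap c\Np .
\]
At inner nodes, use the identities
\begin{align*}
c_1c_2(Y_1\times Y_2)&=(c_1Y_1)\times(c_2Y_2), &
c_1c_2(Y_1\cup Y_2)&=c_2(c_1Y_1)\cup c_1(c_2Y_2),\\
c\,\overline{Y}&=c\Np\cap\overline{cY}, &
c_1c_2(Y_1\cap Y_2)&=c_2(c_1Y_1)\cap c_1(c_2Y_2).
\end{align*}
The constant at a node is the product of the constants at the leaves below it, so it has polynomially many bits.
All the leaves $T/c$ share the gate $T$, and there is no other addition.
The output is $cE_\Phi$ for some $c\ge1$, which is empty if and only if $E_\Phi$ is empty.
Lemma~\ref{lem:easy} and the upper bound of Theorem~\ref{thm:positive} complete the proof.
\end{proof}

Our expressions nest complements, both to define the primes and to alternate quantifiers.
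The existential divisibility formulas of \cite{GLRSS} have no quantifier alternation, and our method does not reach the corresponding class of expressions.

\begin{openquestion}
Is universality decidable for expressions built from singletons and the set $\N$ by $\cup$, $\cap$, $+$ and $\times$, without complement?
\end{openquestion}

\end{document}
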